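# Optimal Ramsey Spanning Trees and Low-Stretch Spanning Trees in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that samples a spanning tree of a weighted $n$-vertex graph with two guarantees. First, for every $k\ge1$, each vertex has stretch $O(k)$ to all other vertices with probability at least $n^{-1/k}$. Second, every pair has expected stretch $O(\log n)$. The distribution does not depend on $k$. For polynomially bounded lengths it is sampled in expected time $O(m\log n+n\log^2 n)$.

The first guarantee gives asymptotically optimal Ramsey spanning trees, improving the stretch $O(k\log\log n)$ of Abraham, Chechik, Elkin, Filtser and Neiman. The second gives the first near-linear-time construction of spanning trees with optimal expected stretch, whose existence was recently proved by Hajiaghayi.

## 1. Introduction

Let $G=(V,E,\ell)$ be a connected undirected graph with $n\ge2$ vertices, $m$ edges and positive edge lengths. Write $d$ for its metric, $B(x,\rho)$ for a closed ball, and $\Delta$ for the ratio of the diameter to the shortest edge length.

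The random tree of Fakcharoenphol, Rao and Talwar (FRT) has three main properties.

1. Every pair has expected stretch $O(\log n)$ [14].
2. It has the *Ramsey property*: each vertex has stretch $O(k)$ to all other vertices with probability $\Omega(n^{-1/k})$. Mendel and Naor [17] proved this for a variant, and Blelloch, Gu and Sun [9] for FRT itself.
3. It can be sampled in $O(m\log n)$ time [9].

The FRT tree is not a subgraph of $G$. Routing, path reporting and preconditioning call for *spanning* trees, for which the best known results are weaker.

**Expected stretch.** Alon, Karp, Peleg and West [5] proved an $\Omega(\log n)$ lower bound and conjectured that it is tight. Following [11, 2], Abraham and Neiman [4] obtained stretch $O(\log n\log\log n)$ in time $O(m\log n\log\log n)$. Hajiaghayi [16] recently proved the conjecture. His construction is deterministic and takes polynomial time, and he leaves near-linear time open.

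**The Ramsey property.** Abraham, Chechik, Elkin, Filtser and Neiman [3] construct a spanning tree in which $n^{1-1/k}$ vertices have stretch $O(k\log\log n)$ to all vertices. This bound is never constant. Elkin and Shabat [13] recently removed the $\log\log n$ factor for weaker objects. They obtain stretch $(2+\varepsilon)k$ with $O(n^{1/k}\log^2 n/\varepsilon)$ spanning trees when each *pair* chooses a tree. They also obtain "almost-Ramsey" covers, in which a vertex chooses a tree for each distance scale. For Ramsey spanning trees, the bound of [3] has remained the best.

Filtser and Zuzic [15] note that no analogue of FRT is known for spanning trees. We obtain both of its stretch guarantees from one quickly sampled spanning tree.

**Theorem 1.** There are an absolute constant $C$ and a randomized algorithm with the following properties. Given $G$, a vertex $o$, and a probability measure $\mu$ on $V$ with full support, it outputs a spanning tree $T$ of $G$. For all $x\in V$ and $\rho\ge0$:

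**(a)** For every real $k\ge1$,
$$\Pr\big[\,d_T(x,y)\le Ck\max\{d(x,y),\rho\}\ \text{ for all }y\in V\,\big]\ \ge\ \mu(B(x,\rho))^{1/k}.$$

**(b)**
$$\mathbb E\max_{y\in B(x,\rho)}d_T(x,y)\ \le\ C\rho\Big(1+\ln\frac1{\mu(B(x,\rho))}\Big).$$

**(c)** Always, $d_T(o,x)\le4\,d(o,x)$.

**(d)** The expected running time is $O\big((m+n\log n)\log(\Delta/\mu_{\min})\big)$, where $\mu_{\min}=\min_v\mu(v)$.

Take $\mu$ uniform. Then (a) with $\rho=0$ is the Ramsey property, and (b) with $\rho=d(x,y)$ gives expected stretch $O(\log n)$. The Ramsey trade-off is optimal up to the constant, even for non-spanning trees: see [8] for $k=o(\log n)$, and [15, Theorem 4] for larger $k$ up to $n^{1-\Omega(1)}$.

**Corollary 2.** Let $k\ge1$.

1. Every $U\subseteq V$ has a subset $U'$ of size at least $|U|^{1-1/k}$ such that one spanning tree has stretch $O(k)$ on all of $U'\times V$.
2. There is a family of at most $kn^{1/k}$ spanning trees in which every vertex has a *home tree* giving it stretch $O(k)$ to all vertices. A family of at most $2kn^{1/k}$ such trees, together with the home trees, can be found in expected time $O(kn^{1/k}(m+n\log n)\log(n\Delta))$.
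3. In the same time one can build a distance oracle of size $O(kn^{1+1/k})$, stretch $O(k)$ and query time $O(1)$, which also reports a corresponding path of $G$ in constant time per edge.

**Corollary 3.** Given an ordering $v_1,\dots,v_n$ of $V$, there is a distribution over spanning trees with both of the following properties. Every pair containing $v_j$ has expected stretch $O(\log(j+1))$. Every pair $x,y$ with $|B(x,d(x,y))|\ge\varepsilon n$ has expected stretch $O(\log(2/\varepsilon))$.

Earlier spanning-tree bounds of this kind include $\tilde O(\log j)$ for $j$ terminals [12] and $\tilde O(\log^2(1/\varepsilon))$ [1].

**Scope.** The existence of a distribution with expected stretch $O(\log n)$ is due to [16]. Part (a), the local form of (b), and their simultaneous attainment in time (d) are new. The stretch bounds hold for arbitrary lengths. Unlike those of [4, 9], our running time has a $\log\Delta$ term. Time is measured on a real RAM with exponentials, logarithms and uniform random reals. The constant $C$ is large, and we do not optimize it.

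### Ideas and credit

We repeatedly cut off *petals*, the pieces introduced by Abraham and Neiman [4] on the basis of the highways of [2]. Section 2 is a self-contained version of that geometry. Truncated exponential radii go back to Bartal [6], random centers to [10, 14], and the telescoping of local growth rates to [14, 7, 17]. Hajiaghayi [16] also combines a protected shortest path with vertex-dependent petal sizes and an increasing rate threshold. He selects centers by computing ball masses, and bounds a weighted sum of stretches.

Our centers are random, and our analysis follows a single vertex. The *height* of a vertex is roughly its distance from the root of its current cluster. At time $\tau$, a petal centered at height $s$ has radius about $s$, drawn with exponential rate about $\tau s$. It lowers the height of every vertex it captures by about $s$. So the risk of being cut, per unit of height lost, is $\tau$ for petals of every size.

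We sample enough centers that a vertex $x$ at height $H$ is unlikely to survive until time $\tau$ unless
$$\tau H^2\lesssim \ln\frac{\mu(B(x,KH))}{\mu(B(x,H/K))},$$
where $K$ is a constant. The right side is the derivative, with respect to $\ln H$, of a potential whose range is $O(\log n)$.

The Ramsey property needs three more ingredients.

- Small petals may cut the neighborhood of $x$ whatever their radius. We therefore postpone them with a small probability.
- Height classes are given boundaries of small mass. This avoids a constant loss at every scale.
- A change of measure turns the potential bound into a lower bound on the probability that $x$ is never cut.

Throughout, $O(\cdot)$ and $\lesssim$ hide only absolute constants.

## 2. Petals

For $X\subseteq V$, let $d_X$ and $B_X$ denote distances and balls in $G[X]$. If $B_X(x,\rho)\subseteq Y\subseteq X$, then $B_Y(x,\rho)=B_X(x,\rho)$, with the same distances from $x$. We use this fact freely.

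A **cluster** is a triple $(X,o,R)$, where $G[X]$ is connected, $o\in X$, and $R$ is a shortest path of $G[X]$ starting at $o$. The path may be trivial. Put $w(e)=\ell(e)/2$ on edges of $R$, and $w(e)=\ell(e)$ elsewhere. Let $\tilde d$ be the $w$-distance in $G[X]$, so that $d_X/2\le\tilde d\le d_X$. The **height** of $v$ is $h(v)=\tilde d(o,v)$.

Fix a $w$-shortest-path tree $S$ rooted at $o$. For $v\in R$, the subpath $R[o,v]$ has $w$-length $d_X(o,v)/2$, and every other $o$–$v$ path is longer. Hence $R\subseteq S$, and $h(v)=d_X(o,v)/2$ on $R$.

Choose a *target* $t\in X\setminus\{o\}$ and a *radius* $0<r\le h(t)/2$. Let $P$ be the path of $S$ from $o$ to $t$, and define
$$g(v)=h(t)-2h(v)+\min_{q\in P}\big(h(q)+2\tilde d(q,v)\big).$$
The **petal** is $W=\{v\in X:g(v)\le r\}$. Put $Y=X\setminus W$ and $z=h(t)-r$. Let $p$ be the first vertex of $P$ with $h(p)\ge z$, and let $p^-$ be its predecessor. If $p\in R$, let $R'$ be the suffix of $R$ starting at $p$. Otherwise let $R'=P[p,t]$.

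**Lemma 4.**

1. We have $g(t)=0$ and $|g(v)-g(v')|\le4d_X(v,v')$. Every vertex of $W$ has height at least $z$.
2. $(Y,o,R\cap Y)$ is a cluster, and its heights are those given by $h$.
3. $(W,p,R')$ is a cluster. Let $h'$ be its height function.
   - If $p\in R$, then $h'(v)\le h(v)-h(p)/2$.
   - If $p\notin R$, then $W\cap R=\emptyset$ and $h'(v)\le h(v)-(h(p)+z)/2$.

   In both cases $h'(v)\le h(v)-h(t)/4$.

*Proof.* The Lipschitz bound follows from $\tilde d\le d_X$. Since $h(q)+2\tilde d(q,v)\ge h(v)$, we have $g(v)\ge h(t)-h(v)$, with equality on $P$. This proves (1). It also shows that $o\in Y$ and $W\cap P=P[p,t]$.

If $v'$ is a child of $v$ in $S$, then $h(v')=h(v)+w(vv')$, so $g(v')\le g(v)$. Thus $W$ is closed under descendants and $Y$ under ancestors. This proves (2).

For (3), take $v\in W$ and a minimizer $q$ for $v$. Then
$$g(v)=\big(h(t)-h(q)\big)+2\big(h(q)+\tilde d(q,v)-h(v)\big).\tag{1}$$
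The second term is nonnegative, so $q\in P[p,t]$. That term does not increase when $v$ is replaced by a vertex on a $w$-shortest $q$–$v$ path. So this path lies in $W$, and $G[W]$ is connected. The inequality $g(v)\le r$ reads
$$h(q)/2+\tilde d(q,v)\le h(v)-z/2.\tag{2}$$

Suppose $p\in R$. Then $R\cap W=R'$, and the weights on $G[W]$ are unchanged. By (2) and $r\le z\le h(p)$,
$$h'(v)\le h(q)-h(p)+\tilde d(q,v)\le h(v)-h(p)+r/2\le h(v)-h(p)/2.$$

Suppose $p\notin R$. No edge of $P[p^-,t]$ belongs to $R$, so $R'$ is also shortest for $\ell$. If $v$ belonged to $R$, then (2) would give
$$2h(v)=d_X(o,v)\le2h(p^-)+\big(h(q)-h(p^-)\big)+2\tilde d(q,v)\le2h(v)+h(p^-)-z.$$
This contradicts $h(p^-)<z$. Hence $W\cap R=\emptyset$, and $w=\ell$ on $G[W]$. Halving the edges of $R'$ and using (2),
$$h'(v)\le\frac{h(q)-h(p)}2+\tilde d(q,v)\le h(v)-\frac{h(p)+z}2.$$
The last assertion follows from $h(p)\ge z\ge h(t)/2$. ∎

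To **cut** the petal means to add the edge $p^-p$ to $T$ and replace $X$ by the clusters $Y$ and $W$. Start from $(V,o,\{o\})$ and cut petals in any way until all clusters are singletons.

**Lemma 5.** For every cluster $(X,o,R)$ that arises, $T[X]$ is a spanning tree of $G[X]$ containing $R$, and $d_T(o,v)\le4h(v)$ for all $v\in X$. Consequently,
$$B(x,L)\subseteq X\quad\Longrightarrow\quad d_T(x,y)\le8h(x)+4L\quad\text{for all }y\in B(x,L).\tag{3}$$

*Proof.* Induct on $|X|$. The graph $T[X]$ consists of $T[Y]$, $T[W]$ and the edge $p^-p$. It is therefore a spanning tree, and it contains $R$ in both cases of Lemma 4(3). For $v\in Y$ the bound holds by induction.

Let $v\in W$. If $p\in R$, then $d_T(o,v)\le2h(p)+4h'(v)\le4h(v)$. Otherwise $(h(p)+z)/2\ge h(p^-)+\ell(p^-p)/2$, and so
$$d_T(o,v)\le4h(p^-)+\ell(p^-p)+4h'(v)\le4h(v).$$
For (3), use $d_T(x,y)\le4h(x)+4h(y)$ and $h(y)\le h(x)+L$. ∎

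This proves Theorem 1(c), however the petals are chosen.

## 3. The algorithm

For integers $a\ge0$, put
$$\lambda_a=16^a,\qquad N_a=\lceil e^{2\lambda_a}\rceil+1,\qquad\theta_a=32^{-(a+1)}.$$
A **round** takes a cluster $(X,o,R)$ with $|X|\ge2$ and cuts petals from it until only $o$ remains. The algorithm runs a round on $(V,o,\{o\})$, and then recursively on every petal, using fresh randomness. By Lemma 4(2), the heights of the remaining vertices do not change during a round.

**Bands.** For each $i\in\mathbb Z$, consider the two *windows* $[4^i,2\cdot4^i)$ and $[2\cdot4^i,4^{i+1})$. The mass of a window is the $\mu$-mass of the vertices of $X$ whose heights lie in it. Let $b_i\in\{\frac32 4^i,\ 3\cdot4^i\}$ be the midpoint of the lighter window, breaking ties arbitrarily. The **bands**
$$V_i=\{v\in X:b_i\le h(v)<b_{i+1}\}$$
partition $X\setminus\{o\}$ and stay fixed during the round.

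**Stages.** Set $Y=X$, and let $-j_0$ be the largest index of a nonempty band. Run stages $j=j_0,j_0+1,\dots$ until $Y=\{o\}$.

> **Stage $j$.** Visit the indices $i\ge-j$ in decreasing order, skipping those with $V_i\cap Y=\emptyset$. At index $i$, let $a=i+j$ be the *level*.
>
> 1. Toss a coin that ends the stage with probability $\theta_a$.
> 2. If the stage continues, repeat the following $N_a$ times, or until $V_i\cap Y$ is empty.
>    - Draw $t\in V_i\cap Y$ with probability proportional to $\mu(t)$.
>    - Draw $u\in[0,1]$ with density proportional to $e^{-8\lambda_au}$.
>    - Cut from the current cluster $Y$ the petal with target $t$ and radius $r=(1+u)4^i/8$.

The radii are admissible, since $r\le4^i/4\le h(t)/2$. A round ends almost surely, because each coin is followed by a cut with probability at least $31/32$. Lemma 4 gives the following fact.

**(F1)** A petal from band $i$ contains only vertices of height at least $b_i-4^i/4$. It lowers their heights by at least $\frac38 4^i$.

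## 4. One round, seen from one vertex

Fix a round on $X$ and a vertex $x\in V_I$. Its height $H$ satisfies $\frac32 4^I\le H<12\cdot4^I$. Set
$$K=2^{14},\qquad D=B_X(x,H/K),\qquad M=\mu\big(B_X(x,KH/2)\big).$$
We need two further facts.

**(F2)** We have $D\subseteq V_{I-1}\cup V_I\cup V_{I+1}$. These three bands consist of vertices of height at most $32H$. All vertices of height at most $32H$ are within $d_X$-distance $66H$ of $x$, so their total mass is at most $M$.

**(F3)** Suppose $x\in Y$ and a target lies in $B_Y(x,H/K)$. Then its petal contains that whole ball, whatever the radius. Indeed, on the ball we have $g\le8H/K<4^{I-1}/8\le r$.

We say that $x$ is *captured* when it is placed in a petal. Call that petal $X'$, and let $H'$ be the height of $x$ in it. Suppose the capture occurs in stage $j$, from band $i$. Put
$$a=i+j,\qquad A=I+j,\qquad\delta=4^{a-A}/32.$$
By (F1), $i\le I+1$. Hence
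$$0\le a\le A+1,\qquad\delta\le\tfrac18,\qquad H'\le(1-\delta)H\le e^{-\delta}H.\tag{4}$$

### 4.1 A guided round

Fix $0\le\rho\le H/K$, and let $B=B_X(x,\rho)$. Let $\mathbb P$ be the true law of the round. For the analysis only, we define a *guided* law $\mathbb Q$ under which $B$ is never split.

Call band $i$ **low** if $4^i<256\rho$. No band $i\ge I-1$ is low. Until $x$ is captured, we change the round in two ways.

**Coins.** A coin at a low band is forced to end the stage.

**Radii.** Suppose a target has been drawn from band $i$ at level $a$, while $B\subseteq Y$. Call $u$ *bad* if its petal would contain some but not all of $B$. This means $\min_Bg\le r<\max_Bg$. Since $g$ varies by at most $8\rho$ on $B$ and the band is not low, the bad values form an interval of length at most
$$\sigma_i=64\rho/4^i\le1/4.$$
If the interval is empty, we change nothing. Otherwise let $u_1\le u_2$ be its endpoints.

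- *Early case: $u_1\le1/2$.* Move the probability of the bad interval proportionally onto $[u_2,1]$. Every value in $[u_2,1]$ captures all of $B$.
- *Late case: $u_1>1/2$.* Condition on $u$ not being bad.

Targets are drawn as before, and nothing is changed after $x$ is captured. Under $\mathbb Q$, the vertex $x$ is captured almost surely, and $B\subseteq X'$.

Call an outcome *forbidden* if these rules exclude it. Every other outcome of a random choice has likelihood ratio $d\mathbb Q/d\mathbb P\ge1$. Let $Z\ge0$ be the sum of the logarithms of these ratios over the round. Then
$$\mathbb P[\text{no forbidden outcome occurs}]=\mathbb E_{\mathbb Q}\,e^{-Z}.\tag{5}$$
For the rest of Section 4 we work under $\mathbb Q$.

**Lemma 6.** Always, $Z\lesssim(\rho/H)\,4^{A+a}$.

*Proof.* Consider a radius drawn at band $i'$ and level $a'$, and put $\gamma=8\lambda_{a'}\ge8$. Let $F(u)$ be its upper tail probability under $\mathbb P$. For $u\le3/4$,
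$$-(\ln F)'(u)=\frac{\gamma}{1-e^{-\gamma(1-u)}}\le2\gamma.$$

In the early case $u_2\le3/4$. The draw contributes to $Z$ only if it captures $x$, and then it contributes $\ln(F(u_1)/F(u_2))\le2\gamma\sigma_{i'}$. So all early cases together contribute at most
$$16\lambda_a\sigma_i=1024\,\rho\,4^{j+a}.$$

In the late case, the bad interval has $\mathbb P$-probability at most $2\gamma e^{-\gamma/2}\sigma_{i'}\le1/2$. The draw therefore contributes at most $4\gamma e^{-\gamma/2}\sigma_{i'}$. Each pair $(i',a')$ is visited at most once, and $i'\ge-j$. So the late cases contribute at most
$$\sum_{i'\ge-j}\sigma_{i'}\sum_{a'\ge0}32\,N_{a'}\lambda_{a'}e^{-4\lambda_{a'}}\lesssim\rho\,4^j.$$

Finally, each stage $j'\le j$ has at most one forced coin. At a low band $i'$ and level $a'=i'+j'$, it contributes
$$(a'+1)\ln32\le4^{a'}\ln32\lesssim\rho\,4^{j'}.$$
These terms also sum to $O(\rho4^j)$. Since $4^j\le12\cdot4^A/H$, the lemma follows. ∎

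### 4.2 The potential

Fix a number $\nu$ with $0<\nu\le\mu(B)$. Define
$$f_X(s)=\ln^+\frac{\mu(B_X(x,s))}{\nu},\qquad\Phi=\int_{1/K}^{K}f_X(sH)\,\frac{ds}{s},$$
where $\ln^+=\max\{\ln,0\}$. Define $\Phi'$ in the same way from $X'$ and $H'$. Both numbers lie in $[0,\ 2\ln K\cdot\ln(1/\nu)]$. Let
$$D'=B_{X'}(x,H/K),\qquad\Lambda=\ln\frac{M}{\mu(D')}.$$
We have $B\subseteq D'\subseteq D$, and so $\Lambda\ge0$.

**Lemma 7.** Always, $\Phi-\Phi'\ge\delta\Lambda$.

*Proof.* The functions $f_{X'}\le f_X$ are nondecreasing. By (4) and $e^{-\delta}\ge1/2$,
$$
\begin{aligned}
\Phi'&\le\int_{e^{-\delta}H/K}^{e^{-\delta}KH}f_{X'}(s)\frac{ds}s\\
&\le\delta f_{X'}(H/K)+\int_{H/K}^{e^{-\delta}KH}f_X(s)\frac{ds}s\\
&\le\delta f_{X'}(H/K)+\Phi-\delta f_X(KH/2).
\end{aligned}
$$
Since $M\ge\mu(D')\ge\nu$, we have $f_X(KH/2)-f_{X'}(H/K)=\Lambda$. ∎

Call the round **paid** if $A\ge2$ and $\Lambda\ge\lambda_{A-2}$. In a paid round,
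$$\Phi-\Phi'\ge2^{-13}\,4^{A+a},\tag{6}$$
which matches Lemma 6. It remains to handle unpaid rounds.

### 4.3 Unpaid rounds

We generate the *first* target from $V_I$ in a specific way. At the start of the round, draw an independent uniform $\xi\in[0,1)$. When this target is needed, list $V_I\cap Y$ with the vertices of $D$ first. Then select the target by applying the inverse distribution function to $\xi$. This does not change its law.

**Lemma 8.** For every integer $\alpha\ge-1$ and every value of $\xi$,
$$\mathbb Q[\text{the round is unpaid and }A=\alpha\mid\xi]\lesssim32^{-\alpha}.$$

*Proof.* We may assume $\alpha\ge2$. Put $j=\alpha-I$ and $\lambda=\lambda_{\alpha-2}$.

On the event in question, $x$ survives stage $j-1$, and $\mu(D')>e^{-\lambda}M$. Throughout that stage $X'\subseteq Y$, so $D'\subseteq B_Y(x,H/K)$. By (F2), some $i'\in\{I-1,I,I+1\}$ satisfies
$$\mu\big(B_Y(x,H/K)\cap V_{i'}\big)>e^{-\lambda}M/3\tag{7}$$
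throughout stage $j-1$. One of two things must have happened in that stage.

*A coin at a band of index at least $I-1$ ended the stage.* These coins are not forced, and their levels are distinct and at least $\alpha-2$. This has probability at most $2\theta_{\alpha-2}$.

*At least $N_{\alpha-2}$ targets were drawn from $V_{i'}$ while (7) held.* By (F3), all of them missed $B_Y(x,H/K)$. At most one of these draws is determined by $\xi$. Any other draw made while (7) holds hits the ball with conditional probability at least $e^{-\lambda}/3$, because $\mu(V_{i'})\le M$. Summing over the three choices of $i'$, this has probability at most
$$3\,(1-e^{-\lambda}/3)^{N_{\alpha-2}-1}\le3\exp(-e^{\lambda}/3).$$

Both bounds are $O(32^{-\alpha})$. ∎

Put $\eta=1-\mu(D)/M$. The next lemma shows that a round usually costs nothing when $D$ holds most of the nearby mass.

**Lemma 9.** If $\eta<1/2$ and $\xi<1-\eta$, then $Z=0$.

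*Proof.* Suppose that $|H-b_{i'}|\le\frac38 4^{i'}$ for some $i'$. Then $H/K<4^{i'}/8$, so all heights in $D$ lie in the window with midpoint $b_{i'}$. Both windows of index $i'$ lie below $4H$, so their total mass is at most $M$ by (F2). Since the lighter window was chosen, $\mu(D)\le M/2$. This contradicts $\eta<1/2$.

It follows that $b_I+\frac38 4^I<H<b_{I+1}-\frac38 4^{I+1}$. As $H/K<4^I/8$, every height in $D$ lies strictly between $b_I$ and $b_{I+1}-4^{I+1}/4$. Thus $D\subseteq V_I$. By (F1), no petal from a higher band can meet $D$, whatever its radius.

No lower band is visited before the first target from $V_I$ is drawn. Up to that moment, therefore, no coin is forced, no radius is bad, and $D\subseteq Y$. Since $\mu(D)/\mu(V_I\cap Y)\ge1-\eta>\xi$, this target lies in $D$. By (F3), every radius captures all of $D\supseteq B$. So the guidance never changes anything. ∎

### 4.4 The one-round inequality

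**Proposition 10.** There is an absolute constant $c>0$ such that:

1. With $\mathbb Q$-probability at least $1/2$, we have $\Phi-\Phi'\ge c$ or $\delta\ge c$.
2. $\mathbb E_{\mathbb Q}Z\lesssim(\rho/H)\,\mathbb E_{\mathbb Q}[\Phi-\Phi']$.

*Proof.* By Lemma 8, there is an absolute constant $\alpha_0$ such that, with probability at least $1/2$, the round is paid or $A\le\alpha_0$. In the first case (6) applies. In the second, $\delta\ge4^{-\alpha_0}/32$. This proves (1).

We have $\Lambda\ge\ln(M/\mu(D))\ge\eta$ and $\eta\le1$. So part (1) and Lemma 7 give
$$\mathbb E_{\mathbb Q}[\Phi-\Phi']\ge c\eta/2.\tag{8}$$

In a paid round, $Z\lesssim(\rho/H)(\Phi-\Phi')$ by Lemma 6 and (6). For unpaid rounds, Lemmas 6 and 8 and the bound $a\le A+1$ give
$$\mathbb E_{\mathbb Q}[Z\,\mathbf 1_{\rm unpaid}\mid\xi]\lesssim\frac\rho H\sum_{\alpha\ge-1}16^\alpha\,32^{-\alpha}\lesssim\frac\rho H.$$
Hence $\mathbb E_{\mathbb Q}[Z\,\mathbf 1_{\rm unpaid}]\lesssim\eta\rho/H$. This is immediate when $\eta\ge1/2$, and follows from Lemma 9 otherwise. Together with (8), it proves (2). ∎

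## 5. The stretch bounds

Fix $x\in V$ and $\rho\ge0$, and put $\nu=\mu(B(x,\rho))$. Let $V=X_0\supset X_1\supset\cdots$ be the sequence in which $X_{s+1}$ is the petal that captures $x$ in the round on $X_s$. Let $H_s$ be the height of $x$ in $X_s$. These heights decrease, and the sequence ends at height $0$ after fewer than $n$ steps.

Choose a threshold $H_*\ge0$ and a positive nondecreasing function $\pi$ on $(H_*,\infty)$ with $\rho\le\pi(H)\le H/K$. Let $\mathbb Q$ now be the law of the whole algorithm when every round with $H_s>H_*$ is guided with radius $\pi(H_s)$. Let $Z_s$ be that round's value of $Z$.

By induction, as long as no forbidden outcome has occurred,
$$B(x,\pi(H_s))\subseteq X_{s+1}\quad\text{whenever }H_s>H_*.\tag{9}$$
Indeed, the radii do not increase. So this ball of $G$ lies in $X_s$, and it is exactly the ball protected in round $s$. Its mass is at least $\nu$, so Proposition 10 applies with the same $\nu$ in every guided round. The potential telescopes, giving an absolute constant $C_0$ with
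$$\mathbb E_{\mathbb Q}\sum_{s:\,H_s>H_*}\frac{H_s}{\pi(H_s)}\,Z_s\ \le\ C_0\ln\frac1\nu.\tag{10}$$

**Proof of Theorem 1(a).** Let $C_1=\max\{K,C_0\}$ and $\varepsilon=1/(C_1k)$. Take $\pi(H)=\varepsilon H$ and $H_*=\rho/\varepsilon$. By (10), $\mathbb E_{\mathbb Q}\sum_sZ_s\le k^{-1}\ln(1/\nu)$. Changing measure as in (5) and applying Jensen's inequality,
$$\mathbb P[(9)\text{ holds}]\ \ge\ \mathbb E_{\mathbb Q}\,e^{-\sum_sZ_s}\ \ge\ \nu^{1/k}.$$

Assume that (9) holds. Given $y$, let $L=\max\{d(x,y),\rho\}$, and let $s$ be the first index with $\varepsilon H_s\le L$. If $s>0$, then $\varepsilon H_{s-1}>L\ge\rho$, so (9) gives $B(x,L)\subseteq X_s$. This inclusion is trivial if $s=0$. By (3),
$$d_T(x,y)\le8H_s+4L\le(8C_1k+4)L.\qquad∎$$

**Proof of Theorem 1(b).** We may assume $\rho>0$. Take $\pi\equiv\rho$ and $H_*=K\rho$. Run the algorithm under its true law $\mathbb P$. Let $\mathcal F_s$ be the event that the first forbidden outcome occurs in round $s$.

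On $\mathcal F_s$ we have $B(x,\rho)\subseteq X_s$. If no forbidden outcome occurs, the same inclusion holds for the first $s$ with $H_s\le K\rho$. So (3) gives
$$\max_{y\in B(x,\rho)}d_T(x,y)\le(8K+4)\rho+8\sum_sH_s\mathbf 1_{\mathcal F_s}.$$

Condition on a history up to the start of round $s$ that has no forbidden outcome and has $H_s>H_*$. By (5), the conditional probability of $\mathcal F_s$ is
$$1-\mathbb E_{\mathbb Q}[e^{-Z_s}\mid\text{history}]\le\mathbb E_{\mathbb Q}[Z_s\mid\text{history}].$$
On such histories $\mathbb P\le\mathbb Q$ as measures, because all likelihood ratios are at least $1$. Therefore, by (10),
$$\mathbb E_{\mathbb P}\sum_sH_s\mathbf 1_{\mathcal F_s}\le\mathbb E_{\mathbb Q}\sum_{s:\,H_s>H_*}H_sZ_s\le C_0\,\rho\ln\frac1\nu.\qquad∎$$

## 6. Running time

**One round.** Let $\operatorname{vol}(X)=\sum_{v\in X}\deg_G(v)$. We show that a round takes expected time $O(\operatorname{vol}(X)+|X|\log n)$.

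One run of Dijkstra's algorithm gives $h$, the tree $S$, and the vertices in order of height. These determine the bands. The restriction of $S$ to $Y$ remains a shortest-path tree throughout the round.

Store each band in a balanced tree with subtree masses, so that sampling and deletion take $O(\log n)$ time. Keep a list of the nonempty bands, and skip stages that would visit none of them. There are fewer than $|X|$ cuts, so the expected number of coins is $O(|X|)$.

To compute a petal, walk from $t$ up to $p$, giving each vertex $q$ on the way the initial key $h(t)-h(q)$. Then run Dijkstra's algorithm in $G[Y]$, with the nonnegative cost $2(w(vv')+h(v)-h(v'))$ on the arc $v\to v'$. Insert a vertex only when its key is at most $r$. By (1), this finds exactly $W$, in time $O(\operatorname{vol}(W)+|W|\log n)$. The petals of a round are disjoint, which proves the bound.

**The number of rounds.** Fix $x$, and apply Section 4 with radius $0$ and $\nu=\mu(x)$. No band is low and no radius is bad, so $\mathbb Q=\mathbb P$. Let $\ell_{\min}$ be the shortest edge length, and consider
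$$\Psi=\Phi+\ln^+(4H/\ell_{\min}).$$
This quantity is nonnegative and never increases. Initially it is $O(\log(\Delta/\mu_{\min}))$.

Every positive height is at least $\ell_{\min}/2$. So by (4), a round with $H>0$ lowers the second term by at least $\delta$. By Proposition 10(1), it lowers $\Psi$ by at least $c/2$ in expectation. Moreover, $x$ is the root of at most one round. Thus $x$ takes part in $O(\log(\Delta/\mu_{\min}))$ rounds in expectation.

Charging $O(\deg_G(x)+\log n)$ to $x$ in each of these rounds proves Theorem 1(d). ∎

**Certifying the stretch.** Within the same time bound we can compute, for every $x$,
$$\kappa(x)=\max_{s:\,H_s>0}\ \frac{H_s}{d(x,V\setminus X_{s+1})},$$
where an empty maximum is $0$. This takes one run of Dijkstra's algorithm inside each petal, started from the edges of $G$ that leave it.

Given $y$, let $s$ be the first index with $H_s\le\kappa(x)d(x,y)$. If $s>0$, then $d(x,V\setminus X_s)\ge H_{s-1}/\kappa(x)>d(x,y)$. So $B(x,d(x,y))\subseteq X_s$ in every case, and (3) gives
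$$d_T(x,y)\le(8\kappa(x)+4)\,d(x,y)\qquad\text{for all }y.\tag{11}$$
In the proof of Theorem 1(a) with $\rho=0$, the event (9) implies $\kappa(x)\le C_1k$. Hence
$$\Pr[\kappa(x)\le C_1k]\ge\mu(x)^{1/k}.\tag{12}$$

## 7. Proofs of the corollaries

**Proof of Corollary 2.** If $|U|=1$, take its element as the root. If $|U|\ge2$, let $\mu$ be the average of the uniform measures on $U$ and on $V$. Then $\mu(x)\ge|U|^{-2}$ for $x\in U$, and $\mu_{\min}\ge1/(2n)$. Put
$$U'=\{x\in U:\kappa(x)\le2C_1k\}.$$
By (12), $\mathbb E|U'|\ge|U|^{1-1/k}$. Together with (11), this proves (1).

For (2), start with $U=V$. Sample a tree, make it the home tree of the vertices in $U'$, remove them from $U$, and repeat. By concavity, one step lowers $|U|^{1/k}$ by at least $k^{-1}|U|^{1/k-1}|U'|$. This is at least $1/k$ in expectation. So the expected number of trees is at most $kn^{1/k}$, which proves existence. For the algorithm, restart whenever the number of trees exceeds $2kn^{1/k}$. By Markov's inequality, each attempt succeeds with probability at least $1/2$.

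For (3), store each tree with parent pointers, weighted depths, and a standard linear-size structure for constant-time lowest common ancestor queries. Answer a query $(x,y)$ in the home tree of $x$. ∎

**Proof of Corollary 3.** Let $\mu$ be the average of the uniform measure and the probability measure that gives $v_j$ mass proportional to $j^{-2}$. Then $\mu(v_j)\ge1/(4j^2)$, and every set of at least $\varepsilon n$ vertices has mass at least $\varepsilon/2$. Apply Theorem 1(b) with $\rho=d(x,y)$. ∎
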